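\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\begin{document}
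\begin{center}
{\bf\Large Extension operators and smoothing operators\\[1.5mm]
on subanalytic sets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X\sub\R^d$ be a closed subanalytic set. We show that the restriction
map $C^\infty(\R^d)\to C^\infty(X)$ has a continuous linear right inverse
if and only if $X$ is semicoherent. Sufficiency is a theorem of Bierstone
and Milman. We prove necessity, and we need only that the identity of
$C^\infty(X)$ is the pointwise limit of a sequence of finite rank operators.
It follows that some compact subanalytic subset of~$\R^5$ has no extension
operator, and that for an infinite compact subanalytic set~$X$ the space
$C^\infty(X)$ either is isomorphic to~$s$ or fails the bounded approximation
property. Moreover, composition with a proper real analytic map has closed
range if and only if it has a complemented kernel. The criterion also
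applies to vector-valued functions and to sections in vector bundles.
\end{abstract}

\section{Introduction and statement of the results}
Let $d\in\N$, $X\sub\R^d$ be closed and $F$ be a Hausdorff locally convex
real vector space. For $\ell\in\N_0\cup\{\infty\}$, we use the compact-open
$C^\ell$-topology on $C^\ell(\R^d,F)$ and the quotient topology on
\[
C^\ell(X,F):=\{G|_X\colon G\in C^\ell(\R^d,F)\}.
\]
We omit $F$ if $F=\R$. Two kinds of operators will be studied.
An \emph{extension operator} for~$X$ is a continuous linear right inverse of
the restriction map
\[
\rho\colon C^\infty(\R^d)\to C^\infty(X).
\]
A sequence of \emph{smoothing operators} on a Fr\'echet space~$\cV$ is a
sequence of continuous linear operators $S_n\colon\cV\to\cV$ of finite rank
which converges pointwise to the identity. For separable~$\cV$, such a
sequence exists precisely when $\cV$ has the \emph{bounded approximation
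property}.\\[2.3mm]
For functions of finite order of differentiability, continuous linear
extension is always possible, by Fefferman's theorem~\cite{Fef}.
For smooth functions, it depends on the geometry of~$X$. If the interior
of~$X$ is dense, extension operators are known for half spaces~\cite{See},
for subanalytic sets~\cite{Bie} and under cusp conditions
(\cite{Fre}, \cite{RaS}); see \cite{Tid} for a functional analytic criterion.
Gl\"ockner~\cite{Glo} passed from scalar to vector-valued functions on convex
sets. He also used extension operators to produce smoothing operators on cubes
\cite[Lemma~12.3]{Glo}. Sets without interior points are harder, because the
values of a function on~$X$ determine some of its derivatives but not others.
Already subsets of the line need not have an extension
operator~\cite{FJW}.\\[2.3mm]
We settle the existence problem for both kinds of operators on all closed
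\emph{subanalytic} sets, that is, on the images of proper real analytic maps.
The answer involves a notion from~\cite{BM3}.
\begin{defn}
Let $X\sub\R^d$ be closed and subanalytic. The \emph{formal local ideal} at
$x\in X$ consists of the formal power series at~$x$ which vanish along all
real analytic arcs in~$X$ starting at~$x$. The set $X$ is \emph{semicoherent}
if it has a locally finite subanalytic stratification such that, along each
stratum, these ideals are generated by finitely many power series whose
coefficients are analytic and subanalytic functions on the stratum.
\end{defn}
Bierstone and Schwarz~\cite{BaS} constructed extension operators for closed
Nash subanalytic sets, a class which contains the closed semianalytic sets.
Bierstone and Milman~\cite{BM3} extended this to all semicoherent sets.
Paw{\l}ucki~\cite{Paw} found a compact subanalytic set which is not
semicoherent; see \cite{FaG} for a recent account. We know of no earlier result
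deciding whether an extension operator exists for any set of this kind.
Our main theorem shows that it never does.
\begin{thm}\label{main}
For a closed subanalytic set $X\sub\R^d$, the following are equivalent:
\begin{itemize}
\item[\rm(a)] $X$ is semicoherent.
\item[\rm(b)] There is an extension operator $C^\infty(X)\to C^\infty(\R^d)$.
\item[\rm(c)] For every sequentially complete locally convex space~$F$, the
restriction map $C^\infty(\R^d,F)\to C^\infty(X,F)$ has a continuous linear
right inverse.
\item[\rm(d)] $C^\infty(X)$ admits a sequence of smoothing operators.
\end{itemize}
\end{thm}
The new implication is (d)$\Rightarrow$(a). Of the others, (a)$\Rightarrow$(b)
is the theorem of Bierstone and Milman, (b)$\Rightarrow$(c) follows by the
method of \cite[Theorem~1.3]{Glo}, and the rest is standard.\\[2.3mm]
For compact sets we obtain a dichotomy. As usual, $s$ is the space of
rapidly decreasing sequences.
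\begin{cor}\label{dicho}
Let $X\sub\R^d$ be an infinite, compact subanalytic set.
\begin{itemize}
\item[\rm(a)] If $X$ is semicoherent, then $C^\infty(X)\cong s$.
\item[\rm(b)] Otherwise, the nuclear Fr\'echet space $C^\infty(X)$ does not
embed into any Fr\'echet space with a continuous norm and a sequence of
smoothing operators. In particular, it fails the bounded approximation
property, has no Schauder basis and does not embed into~$s$.
\end{itemize}
\end{cor}
The first nuclear Fr\'echet spaces without the bounded approximation property
were built for the purpose by Dubinsky~\cite{Dub} and Vogt~\cite{Vo1}.
Part~(b) shows that such spaces occur as algebras of smooth functions in real
analytic geometry. Indeed, Paw{\l}ucki's set gives:
\begin{cor}\label{exa}
There is a compact $3$-dimensional subanalytic set $X\sub\R^5$ which has no
extension operator and for which $C^\infty(X)$ fails the bounded
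approximation property.
\end{cor}
For this set, $\rho$ does not even have a $C^1$ right inverse on a non-empty
open subset of $C^\infty(X)$, as its derivative would be an extension operator.
So the submersion theorems for restriction maps in \cite{RaS} and \cite{Glo}
have no analogue for general subanalytic sets.\\[2.3mm]
Theorem~\ref{main} also links the splitting of kernels to the
composite function problem, which goes back to Whitney and Glaeser.
\begin{cor}\label{compo}
Let $\phi\colon M\to\R^d$ be a proper real analytic map. Then
$\phi^*\colon C^\infty(\R^d)\to C^\infty(M)$, $G\mapsto G\circ\phi$ has closed
range if and only if its kernel is complemented.
\end{cor}
\begin{cor}\label{bundle}
Let $B\sub\R^d$ be a closed real analytic submanifold, $X\sub B$ be closed and
subanalytic, and $E\to B$ be a smooth vector bundle of finite, positive rank.
Give the restrictions to~$X$ of smooth sections the quotient topology.
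Then restriction of sections to~$X$ has a continuous linear right inverse if
and only if $X$ is semicoherent.
\end{cor}
All of this rests on a statement about jets. Write $j^k_xG$ for the Taylor
polynomial of order~$k$ of a function~$G$ at~$x$, and put
\[
I^m:=\{G\in C^m(\R^d)\colon G|_X=0\},\qquad I:=I^\infty.
\]
\begin{defn}\label{negl}
A function $G\in C^k(\R^d)$ is \emph{$k$-negligible at~$x$} if
$j^k_xG\in j^k_xI$. A set $A\sub\R^d$ is \emph{stable} if for each $k\in\N_0$
there is an $m\geq k$ such that every $G\in I^m$ is $k$-negligible at every
point of~$A$.
\end{defn}
Finite unions of stable sets are stable, and $\R^d\setminus X$ is stable.
Stability is a form of the uniform Chevalley estimate of~\cite{BM3};
compare also \cite[Corollary~2.10]{BMP2}.
\begin{thm}\label{core}
Let $X\sub\R^d$ be closed and subanalytic, and $\Omega\sub\R^d$ be an open ball.
Assume that there is a $p\in\N_0$ with the following property:
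\begin{itemize}
\item[$(*)$] For each $k\in\N_0$ there is an $m\geq\max\{k,p\}$ such that every
$G\in I^m$ which is $p$-negligible at all points of~$\R^d$ is $k$-negligible at
all points of~$\Omega$.
\end{itemize}
Then $\Omega$ is stable.
\end{thm}
In Section~\ref{sec-smoo}, we show that smoothing operators imply~$(*)$ for an
arbitrary closed set. Subanalyticity enters in Section~\ref{sec-rel}. Along a
cell in~$X$, the generic formal relations have a standard basis whose
coefficients are quotients of analytic functions. This device is due to
Bierstone and Milman (\cite{BM1}, \cite{BM3}). There are infinitely many
coefficients, and we must confine all of their poles to one subanalytic set of
smaller dimension. Condition~$(*)$ gives access only to multiples of the
relations by functions which vanish to high order on the closure~$Z$ of the set
of poles, and $Z$ need not be subanalytic. In Section~\ref{sec-core}, we move
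to a point at which $Z$ is formally dense in a smooth submanifold, and there
we recover the relations from their multiples. Section~\ref{sec-final}
contains the remaining proofs. We do not characterize the existence of
extension operators for closed sets which are not subanalytic.

\section{Preliminaries on subanalytic sets and smooth functions}
We list the published results to be used and deduce a lifting lemma.
A function $G$ is \emph{$k$-flat} on a set if $j^k_xG=0$ at each of its points,
and \emph{flat} if this holds for all~$k$.
\begin{numba}\label{omin}
We call globally subanalytic sets and maps \emph{definable}. Compact
subanalytic sets are definable, and so are the derivatives of definable
analytic functions. The definable sets form an o-minimal structure with
analytic cell decomposition, and $\dim(\overline{A}\setminus A)<\dim A$ for
each non-empty definable set~$A$ (see \cite{DaM}).
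\end{numba}
\begin{numba}\label{unif}
Each non-empty compact subanalytic set is the image of a compact real analytic
manifold~$M$ under a real analytic map \cite[Theorem~0.1]{BM2}. We may take
$M$ to be a finite disjoint union of copies of $(\R/2\pi{\mathbb Z})^n$.
To see this, cover the manifold by finitely many closed coordinate cubes and
parametrize these by $(\cos t_1,\ldots,\cos t_n)$.
\end{numba}
\begin{numba}\label{bmp}
We need a special case of the composite function theorem of Bierstone, Milman
and Paw{\l}ucki \cite[\S1]{BMP1}:\\[2mm]
\emph{Let $\phi\colon M\to\R^d$ be real analytic with $M$ compact, and let
$Y\sub\phi(M)$ be closed and subanalytic. For each $m\in\N_0$, there is an
$\ell(m)\geq m$ with the following property. If $\Phi\in C^\infty(\R^d)$ and
$\Phi\circ\phi$ is $\ell(m)$-flat on $\phi^{-1}(Y)$, then some
$\Phi'\in C^m(\R^d)$ is $m$-flat on~$Y$ and agrees with~$\Phi$ on~$\phi(M)$.}
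\end{numba}
\begin{numba}\label{bm}
The definition of semicoherence will be used only through the following facts
(\cite[Theorems~1.13 and~1.23]{BM3} and \cite[\S1]{BMP1}):\\[2mm]
\emph{Let $\phi\colon M\to\R^d$ be a proper real analytic map with image~$X$.
Then $X$ is semicoherent if and only if
$C^\infty(X)=\bigcap_{m\in\N_0}C^m(X)$, and this holds if and only if
$\phi^*C^\infty(\R^d)$ is closed in $C^\infty(M)$. Every semicoherent set has
an extension operator.}
\end{numba}
\begin{numba}\label{spec}
If $J$ is an ideal of $C^\infty(\R^d)$, its closure in $C^k(\R^d)$ is an ideal
of $C^k(\R^d)$ with the same $k$-jets. Hence Whitney's spectral theorem
(\cite{Whi}, \cite[Chapter~II]{Mal}) yields:\\[2mm]
\emph{A function $G\in C^k(\R^d)$ lies in the closure of~$J$ if and only if
$j^k_xG\in j^k_xJ$ for all $x\in\R^d$.}
\end{numba}
The next lemma is a Mittag-Leffler argument of a familiar kind.
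\begin{la}\label{ML}
Let $X,Y\sub\R^d$ be closed, $\Omega\sub\R^d$ be open and $L\sub\Omega$ be
compact. Assume that $\Omega\setminus Y$ is stable. Let $f\colon X\to\R$ be a
function which, for each $m\in\N_0$, has an extension $G_m\in C^m(\R^d)$ that
is $m$-flat on~$Y$ and supported in~$L$. Then $f$ has a smooth extension which
is flat on~$Y$.
\end{la}
\begin{proof}
Let $J$ be the ideal of all $H\in I$ which are flat on~$Y$. Cut-off functions
show that $j^k_xJ=j^k_xI$ for $x\notin Y$. Choose $m_1<m_2<\cdots$ such that
$m_k$ has the property in Definition~\ref{negl} for $k$ and
$\Omega\setminus Y$. Put $D_k:=G_{m_{k+1}}-G_{m_k}\in I^{m_k}$. Then
$j^k_xD_k\in j^k_xJ$ for $x\in\Omega\setminus Y$, and $j^k_xD_k=0$ for all
other~$x$. By~\ref{spec}, there is an $H_k\in J$ such that the derivatives of
$D_k-H_k$ up to order~$k$ are bounded by $2^{-k}$ on the ball of radius~$k$
around~$0$. Let $G:=G_{m_1}+\sum_{k\geq1}(D_k-H_k)$. For each $i\in\N$,
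\[
G=G_{m_i}-\sum_{k<i}H_k+\sum_{k\geq i}(D_k-H_k),
\]
and the last series converges in $C^i(\R^d)$. So $G$ is $C^i$, it is $i$-flat
on~$Y$, and $G|_X=f$.
\end{proof}

\section{A consequence of the existence of smoothing operators}\label{sec-smoo}
The argument in this section adapts the known fact that a Fr\'echet space with
a continuous norm and the bounded approximation property is countably normed,
which underlies the examples in \cite{Dub} and~\cite{Vo1}.
\begin{prop}\label{cn}
Let $X\sub\R^d$ be any closed set and $\Omega$ be an open ball. Assume one of
the following:
\begin{itemize}
\item[\rm(i)] $C^\infty(X)$ admits a sequence of smoothing operators;
\item[\rm(ii)] $C^\infty(X)$ embeds into a Fr\'echet space with a continuous
norm and a sequence of smoothing operators.
\end{itemize}
Then $(*)$ holds for some $p\in\N_0$.
\end{prop}
\begin{proof}
For $f\in C^\infty(X)$, let $\|f\|_k$ be the infimum of
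$\|G\|_{C^k(\overline{\Omega})}$ over all smooth extensions~$G$ of~$f$.
In both cases there are a Fr\'echet space~$\cV$, a continuous linear map
$\iota\colon C^\infty(X)\to\cV$ and continuous finite rank operators
$T_n\colon C^\infty(X)\to\cV$ such that:
\begin{itemize}
\item $T_n\to\iota$ pointwise;
\item some continuous seminorm $q$ on~$\cV$ is a norm on the range of
each~$T_n$;
\item for each~$k$, some continuous seminorm $q_k$ on~$\cV$ satisfies
$\|f\|_k\leq q_k(\iota f)$.
\end{itemize}
In case~(ii), let $\iota$ be the embedding and $T_n:=S_n\circ\iota$.
In case~(i), choose $\theta\in C^\infty_c(\R^d)$ with $\theta=1$
near~$\overline{\Omega}$. Put $\cV:=C^\infty(X)$, $\iota f:=\theta f$,
$T_nf:=\theta S_nf$ and $q_k:=\|\cdot\|_k$, and let $q$ be the supremum of the
absolute value on $X\cap\supp\theta$.

By the Banach--Steinhaus theorem, $G\mapsto\sup_nq(T_n\rho G)$ is a continuous
seminorm on $C^\infty(\R^d)$. It is therefore continuous in the
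$C^p$-topology for some~$p$. Given~$k$, the seminorm
\[
\tau(G):=\sup_nq_k\big((\iota-T_n)\rho G\big)
\]
is likewise continuous in the $C^m$-topology for some $m\geq\max\{k,p\}$.

Let $G\in I^m$ be $p$-negligible everywhere. Choose $G_j\in C^\infty(\R^d)$
with $G_j\to G$ in $C^m(\R^d)$. By~\ref{spec}, there are $H_j\in I$ with
$H_j\to G$ in $C^p(\R^d)$. Put $f_j:=\rho G_j=\rho(G_j-H_j)$.
For fixed~$n$ we get $q(T_nf_j)\to0$. As $T_n$ has finite rank, also
$q_k(T_nf_j)\to0$. Now
\[
\|f_j\|_k\leq q_k(T_nf_j)+q_k\big((\iota-T_n)f_i\big)+\tau(G_j-G_i).
\]
Let first $j$, then $n$, and then $i$ tend to infinity. This shows that
$\|f_j\|_k\to0$. So there are $H_j'\in I$ with
$\|G_j-H_j'\|_{C^k(\overline{\Omega})}\to0$. For $x\in\Omega$, the jet $j^k_xG$
is thus a limit of elements of the finite-dimensional space $j^k_xI$, and hence
belongs to it.
\end{proof}

\section{Formal relations along a cell}\label{sec-rel}
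In this section, $X\sub\R^d$ is closed and subanalytic and $\Omega$ is an open
ball which meets~$X$. Choose $\phi\colon M\to\R^d$ as in~\ref{unif} with
$\phi(M)=X\cap\overline{\Omega}$. We fix a compact subanalytic set
$Y\sub\phi(M)$ and assume that
\begin{equation}\label{hyp}
\Omega\setminus Y\mbox{ is stable}\qquad\mbox{and}\qquad
0\leq e:=\dim(Y\cap\Omega)<d.
\end{equation}
Put $r:=d-e$. Condition $(*)$ is not used in this section.
\begin{la}\label{cells}
Up to a definable set of dimension $<e$, the set $Y\cap\Omega$ is a finite
union of sets~$\Gamma$ with the following properties:
\begin{itemize}
\item[\rm(a)] $\Gamma$ is relatively open in~$Y$.
\item[\rm(b)] After a permutation of the coordinates, $\Gamma$ is the graph of
a definable analytic map $h\colon U\to\R^r$ on a connected open set
$U\sub\R^e$.
\item[\rm(c)] There is a family $\Sigma$ of definable analytic maps
$\sigma\colon U\to M$ with $\phi(\sigma(u))=(u,h(u))$, whose images cover
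$\phi^{-1}(\Gamma)$.
\end{itemize}
\end{la}
\begin{proof}
Decompose $Y\cap\Omega$ into analytic cells. From each $e$-dimensional cell,
remove the closures of the other cells. By~\ref{omin}, we lose only a set of
dimension $<e$. What remains of the cell is relatively open in~$Y$. After a
permutation of the coordinates, it is the graph of a definable analytic map~$h$
on an open set $U'\sub\R^e$. Represent the points of~$M$ by the points of
finitely many cubes $[0,2\pi]^n$, and take an analytic cell decomposition of
\[
\{(u,a)\in U'\times M\colon\phi(a)=(u,h(u))\}.
\]
Let $U$ be one of the open cells of the induced decomposition of~$U'$.
Each cell over~$U$ is a union of graphs of definable analytic maps on~$U$:
at each stage in the construction of the cell, take either the defining
function or a constant convex combination of the two bounding functions.
This gives~(c). The cells in~$U'$ which are not open have dimension $<e$.
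\end{proof}
\begin{numba}\label{coord}
Fix one such $\Gamma$. On $U\times\R^r$ we use the analytic coordinates
\[
u:=(x_1,\ldots,x_e),\qquad y:=(x_{e+1},\ldots,x_d)-h(u).
\]
Then $\Gamma=\{y=0\}$, and we identify $U$ with~$\Gamma$. For
$G\in C^m(\R^d)$ and $|\gamma|\leq m$, put
\[
G_\gamma(u):=\frac{1}{\gamma!}\,\partial_y^\gamma G(u,0),\qquad
\mbox{so that}\quad G_\gamma\in C^{m-|\gamma|}(U).
\]
We call $\sum_{|\gamma|\leq m}G_\gamma y^\gamma$ the \emph{normal series}
of~$G$. For a power series~$Q$ in~$y$, the coefficient of $y^\gamma$ is denoted
by~$Q_\gamma$ and the truncation at order~$k$ by~$\pi_kQ$.
Let $\cO$ be the ring of definable analytic functions on~$U$. It is an integral
domain, as $U$ is connected. Let $\K$ be its field of fractions.
\end{numba}
\begin{numba}\label{rel}
Let $\kappa:=(\phi_1,\ldots,\phi_e)\colon M\to\R^e$ and
$\eta:=y\circ\phi\colon\kappa^{-1}(U)\to\R^r$. Since $\kappa\circ\sigma=\id_U$
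for $\sigma\in\Sigma$, the map $\kappa$ is a submersion at each point of
$\phi^{-1}(\Gamma)$. If $A$ is the Jacobian matrix of~$\kappa$, the columns
$\xi_1,\ldots,\xi_n$ of
\[
\det(AA^{\top})\,{\bf 1}-A^{\top}\adj(AA^{\top})A
\]
are analytic vector fields on~$M$. They annihilate~$\kappa$, and they span the
tangent spaces of its fibres at all points where $\kappa$ is a submersion.
(If $e=0$, take the coordinate vector fields.)

For $u\in U$ and $\ell\in\N_0$, let $\cR^\ell_u$ be the set of all
$Q\in\R[[y]]$ such that
\begin{equation}\label{eqs}
\sum_{|\gamma|\leq\ell}(\xi_{j_1}\cdots\xi_{j_i}\eta^\gamma)(\sigma(u))\,
Q_\gamma=0
\end{equation}
for all $\sigma\in\Sigma$, $0\leq i\leq\ell$ and $j_1,\ldots,j_i$.
We have $\eta(\sigma(u))=0$. So (\ref{eqs}) says that the restriction of
$(\pi_\ell Q)\circ\eta$ to the fibre $\kappa^{-1}(u)$ is $\ell$-flat at every
point $\sigma(u)$. Hence $\cR^\ell_u$ is an ideal containing $(y)^{\ell+1}$.
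If $G\in I^\ell$, then $G\circ\phi=0$, and Taylor's formula shows that the
normal series of~$G$ at~$u$ lies in~$\cR^\ell_u$.

The coefficients in (\ref{eqs}), as functions of~$u$, belong to~$\cO$.
Let $\cR^\ell\sub\K[[y]]$ be the space of solutions over~$\K$.
It contains $(y)^{\ell+1}$. It is an ideal, as we see by truncating a solution,
clearing denominators and evaluating at the points of~$U$. The terms with
$|\gamma|>i$ in (\ref{eqs}) vanish, whence $\cR^{\ell+1}\sub\cR^\ell$.
We call
\[
\cR:=\bigcap_{\ell\in\N_0}\cR^\ell\sub\K[[y]]
\]
the ideal of \emph{generic relations} along~$\Gamma$.
\end{numba}
\begin{numba}\label{diag}
Order $\N_0^r$ by comparing $(|\beta|,\beta_1,\ldots,\beta_r)$
lexicographically. This order is compatible with addition, and each element has
finitely many predecessors. Let $\fN$ be the set of the least exponents of the
non-zero elements of~$\cR$, and put $\Delta:=\N_0^r\setminus\fN$. By Dickson's
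lemma, $\fN$ is a finite union of sets $\beta+\N_0^r$. The exponents $\beta$ in
the minimal such representation are the \emph{vertices} of~$\fN$.

The ideal $\cR$ is closed in the $(y)$-adic topology. Successive elimination of
coefficients therefore gives, for each $\beta\in\fN$, a unique element of~$\cR$
of the form
\[
g_\beta=y^\beta-\sum_{\gamma\in\Delta,\;\gamma>\beta}c_{\beta\gamma}\,y^\gamma,
\qquad c_{\beta\gamma}\in\K.
\]
We set $c_{\beta\gamma}:=0$ if $\gamma<\beta$. Each $Q\in\cR$ equals
$\sum_{\beta\in\fN}Q_\beta g_\beta$, since the difference lies in~$\cR$ and has
no exponents in~$\fN$. In other words,
\begin{equation}\label{E}
Q_\gamma+\sum_{\beta\in\fN,\;\beta<\gamma}c_{\beta\gamma}Q_\beta=0
\qquad\mbox{for all $\gamma\in\Delta$.}
\end{equation}
\end{numba}
\begin{la}\label{chev}
For each $k\in\N_0$ there is a $\lambda(k)\geq2k$ with the following property.
If $\gamma\in\Delta$ and $|\gamma|\leq k$, then there is a non-zero $D\in\cO$
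such that $Dc_{\beta\gamma}\in\cO$ for all~$\beta$ and
\[
DG_\gamma+\sum_{\beta\in\fN,\;\beta<\gamma}(Dc_{\beta\gamma})\,G_\beta=0
\quad\mbox{on $U$, for all $G\in I^{\lambda(k)}$.}
\]
\end{la}
\begin{proof}
We first recall the proof of Chevalley's lemma. The finite-dimensional spaces
$\pi_k\cR^\ell$ decrease with~$\ell$, so they equal some $W_k$ for
$\ell\geq\lambda(k)$. We may assume that $\lambda(k)\geq 2k$. Clearly
$\pi_kW_{k+1}=W_k$. So each element of~$W_k$ extends to a series~$Q$ with
$\pi_\ell Q\in W_\ell\sub\pi_\ell\cR^\ell$ for all~$\ell$. Then $Q\in\cR$.
Thus $\pi_k\cR^{\lambda(k)}=\pi_k\cR$.

It follows that the linear form in (\ref{E}) vanishes on $\cR^{\lambda(k)}$.
It is therefore a $\K$-linear combination of finitely many of the forms
(\ref{eqs}) with $\ell=\lambda(k)$. Clear denominators, and use that the normal
series of $G\in I^{\lambda(k)}$ satisfies (\ref{eqs}) at each $u\in U$.
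\end{proof}
Conversely, relations are realized by functions which vanish on~$X$.
\begin{la}\label{real}
Let $V\sub U$ be open and $\chi\in C^\infty_c(V)$. Choose an open set
$W\sub\Omega\cap(V\times\R^r)$ with $W\cap Y=V$.
\begin{itemize}
\item[\rm(a)] Let $m\in\N_0$ and $\ell:=\ell(m)$ be as in~{\rm\ref{bmp}}.
If $P\in C^\infty(V)[y]$ and $P(u)\in\cR^\ell_u$ for all $u\in V$, then there
is a $G\in I^m$ with compact support in~$W$ such that $G-\chi P$ is $m$-flat
on~$V$.
\item[\rm(b)] If $P\in C^\infty(V)[[y]]$ and $P(u)\in\cR^\ell_u$ for all
$u\in V$ and all $\ell\in\N_0$, then some $H\in I$ has the normal
series~$\chi P$.
\end{itemize}
\end{la}
\begin{proof}
The set $W$ exists by Lemma~\ref{cells}(a). In both cases, Borel's lemma with
parameters provides a $\Phi\in C^\infty_c(W)$ with normal series~$\chi P$.

We claim that $\Phi\circ\phi$ is $\ell$-flat on $\phi^{-1}(Y)$ whenever
$P(u)\in\cR^\ell_u$ for all $u\in V$. Only points $a$ with $\phi(a)\in V$ need
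attention. Write $a=\sigma(u_0)$ with $\sigma\in\Sigma$. Near~$a$, choose
coordinates $(u,t)$ on~$M$ in which $\kappa(u,t)=u$ and $\sigma(u)=(u,0)$.
By~\ref{rel}, we have $\partial_t^\delta(\Phi\circ\phi)(u,0)=0$ for all $u$
near~$u_0$ and all $|\delta|\leq\ell$. Differentiating in~$u$ proves the claim.

Fix $\theta\in C^\infty_c(W)$ with $\theta=1$ on $\supp\Phi$. If the claim
applies with $\ell=\ell(m)$, then~\ref{bmp} gives a $\Phi'_m\in C^m(\R^d)$ which
is $m$-flat on~$Y$ and agrees with~$\Phi$ on $X\cap\overline{\Omega}$.
Then $\theta\Phi'_m=\Phi$ on all of~$X$. For~(a), take $G:=\Phi-\theta\Phi'_m$.
In~(b), the functions $\theta\Phi'_m$ exist for all~$m$. By (\ref{hyp}) and
Lemma~\ref{ML}, there is a smooth function $\Phi'$ which is flat on~$Y$ and
agrees with~$\Phi$ on~$X$. Take $H:=\Phi-\Phi'$.
\end{proof}
\begin{numba}\label{regular}
For $z\in U$, Taylor expansion embeds $\K$ into the field of fractions of
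$\R[[u-z]]$. We say that $c\in\K$ is \emph{regular at~$z$} if its image lies in
$\R[[u-z]]$. As $\R[[u-z]]$ is faithfully flat over the ring of convergent
series, $c$ then extends analytically to a neighbourhood of~$z$. So an element
which is regular at all points of an open set is an analytic function on that
set.
\end{numba}
\begin{la}\label{nopoles}
Let $V\sub U$ be an open set on which all $c_{\beta\gamma}$ are regular.
Then every $G\in I^{\lambda(k)}$ is $k$-negligible at every point of~$V$.
In particular, $V$ is stable.
\end{la}
\begin{proof}
Let $z\in V$. The series $g_\beta$ have analytic coefficients on~$V$, and they
satisfy all equations (\ref{eqs}) at each point of~$V$, by continuity.
By Lemma~\ref{real}(b), there are $H^\beta\in I$ whose normal series equal
$g_\beta$ near~$z$. The zero set of the function $D$ in Lemma~\ref{chev} is
nowhere dense, so we may cancel~$D$ on~$V$. Hence the normal series of
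\[
G-\sum_{\beta\in\fN,\;|\beta|\leq k}G_\beta(u)\,H^\beta
\]
vanishes up to order~$k$ near~$z$. This function is $C^k$, since
$\lambda(k)\geq2k$. It follows that its $k$-jet at~$z$ is zero. Each summand has
its $k$-jet at~$z$ in the ideal $j^k_zI$, and hence so has~$G$.
\end{proof}
The last lemma recovers the relations of low order from those of high order.
Let $b_0\geq1$ be an upper bound for $|\beta|$ over the vertices~$\beta$
of~$\fN$, and put
\[
b:=rb_0.
\]
\begin{la}\label{triang}
Let $z\in U$ and $N\in\N$. Assume that $c_{\beta\gamma}$ is regular at~$z$
whenever $|\beta|\geq N$ or $|\gamma|<b$. Then all $c_{\beta\gamma}$ are regular
at~$z$.
\end{la}
\begin{proof}
Fix $\beta\in\fN$, and suppose that $\gamma\in\Delta$ is the least exponent for
which $c_{\beta\gamma}$ is not regular at~$z$. Then $|\gamma|\geq b$, so
$\gamma_i\geq b_0$ for some~$i$. Let $\ve_i$ be the $i$th unit vector.
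We have $\gamma':=\gamma+N\ve_i\in\Delta$. Indeed, a vertex which lies
componentwise below~$\gamma'$ would also lie componentwise below~$\gamma$.

Apply (\ref{E}) to $Q:=y_i^Ng_\beta\in\cR$ and the exponent~$\gamma'$.
As $Q_{\gamma'}=-c_{\beta\gamma}$, we get
\[
c_{\beta\gamma}=\sum_{\beta'\in\fN,\;\beta'<\gamma'}
c_{\beta'\gamma'}\,Q_{\beta'}.
\]
If $Q_{\beta'}\neq0$, then $\beta'=\delta+N\ve_i$ with $\delta<\gamma$.
In this case $Q_{\beta'}$ is the coefficient of $y^\delta$ in~$g_\beta$, which
is regular by the choice of~$\gamma$. Also $c_{\beta'\gamma'}$ is regular, as
$|\beta'|\geq N$. So $c_{\beta\gamma}$ is regular at~$z$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{core}}\label{sec-core}
We retain the setting of Section~\ref{sec-rel} and now assume~$(*)$ as well.
The theorem will follow by induction from:
\begin{prop}\label{key}
There is a non-zero $D_0\in\cO$ such that all $c_{\beta\gamma}$ are regular on
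$U_0:=\{u\in U\colon D_0(u)\neq0\}$.
\end{prop}
\begin{proof}
Put $N:=b+p+1$. Choose $m\geq\max\{N,\lambda(p)\}$ so large that $(*)$ holds for
$k=N$, and that every element of $I^m$ is $p$-negligible at all points of
$\Omega\setminus Y$. This is possible by~(\ref{hyp}). Let $\ell:=\ell(m)\geq m$
be as in~\ref{bmp}. Only finitely many non-zero $c_{\beta\gamma}$ have
$|\gamma|\leq\ell$. Let $D_0$ be a common denominator for them.
For each vertex~$\beta$, the polynomial $P_\beta:=\pi_\ell g_\beta$ then has
analytic coefficients on~$U_0$, and $P_\beta(u)\in\cR^\ell_u$ for all
$u\in U_0$.

Let $Z$ be the set of those $u\in U_0$ which have no neighbourhood on which all
$c_{\beta\gamma}$ are regular. We suppose that $Z\neq\emptyset$ and derive a
contradiction.\\[2.3mm]
\emph{Step 1: Coordinates adapted to~$Z$.}
We use a device from Glaeser's work on paratangent spaces~\cite{Gla}.
Let $e'\geq0$ be the largest number for which there are a point of~$Z$ and $e'$
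smooth functions near it which vanish on~$Z$ and have linearly independent
differentials. Choose such functions $v'=(v'_1,\ldots,v'_{e'})$. Complete them
to a smooth coordinate system $(v,v')$ on an open set $V\sub U_0$ which
meets~$Z$, with $v'=0$ on $Z\cap V$. If a smooth function on an open subset
of~$V$ vanishes on~$Z$, then so do its partial derivatives with respect to~$v$,
by the maximality of~$e'$. Iterating, we obtain:
\begin{equation}\label{dense}
\parbox{0.8\textwidth}{If a smooth function on an open subset of~$V$ vanishes
on~$Z$, then its $v$-derivatives of all orders vanish on~$Z$.}
\end{equation}
Put $w:=(v',y)$. Then $(v,w)$ are coordinates on $V\times\R^r$, and $w=0$ on
$Z\cap V$. For $z\in Z\cap V$ and $H\in I$, consider the polynomial
\[
t_z(H):=\sum_{|\delta|<N}\frac{1}{\delta!}\,\partial_w^\delta H(z)\,w^\delta.
\]
Let $\mu$ be the maximum of $\dim t_z(I)$ over $z\in Z\cap V$. By continuity, it
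is attained on a relatively open subset of $Z\cap V$. After shrinking~$V$, we
may thus assume that $Z\cap V\neq\emptyset$ and
\begin{equation}\label{rank}
\dim t_z(I)=\mu\qquad\mbox{for all $z\in Z\cap V$.}
\end{equation}
We shall show that all $c_{\beta\gamma}$ are regular at each $z\in Z\cap V$.
They are regular on $V\setminus Z$ by the definition of~$Z$. So they will be
regular on all of~$V$, contradicting $Z\cap V\neq\emptyset$.

Fix $z\in Z\cap V$, and translate $v$ so that $z$ is the origin. Let
\[
\fa\sub\R[[v,w]]=\R[[u-z]][[y]]
\]
be the ideal of Taylor series at~$z$ of the elements of~$I$. For a
vertex~$\beta$, put
\[
q_\beta:=y^\beta-\sum_{\gamma\in\Delta,\;|\gamma|=|\beta|}
c_{\beta\gamma}(z)\,y^\gamma.
\]
This is the homogeneous part of lowest degree of $P_\beta|_{v=0}$, viewed as a
series in~$w$.\\[2.3mm]
\emph{Step 2: Use of $(*)$.}
Let $\beta$ be a vertex and $\alpha$ be a multi-index for~$w$ with
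$|\alpha|=N-|\beta|$. Then $|\alpha|\geq p+1$. Apply Lemma~\ref{real}(a) to
$P_\beta$, with a function $\chi\in C^\infty_c(V)$ which equals~$1$ near~$z$.
We obtain $G\in I^m$ with compact support in~$W$ and $j^m_zG=j^m_z P_\beta$.
The function $w^\alpha G$, extended by zero, lies in~$I^m$. It is $p$-negligible
at every point of~$\R^d$:
\begin{itemize}
\item at the points of $Z\cap V$, its $p$-jet is zero;
\item at the points of $V\setminus Z$, Lemma~\ref{nopoles} applies;
\item at the points of $\Omega\setminus Y$, we use the choice of~$m$;
\item near all other points it vanishes, since $W\sub\Omega$ and $W\cap Y=V$.
\end{itemize}
By~$(*)$, there is an $H\in I$ with $j^N_zH=j^N_z(w^\alpha P_\beta)$.
So the Taylor series of~$H$ at~$z$ satisfies
\begin{equation}\label{lead}
\widehat{H}(0,w)\equiv w^\alpha q_\beta\quad\mbox{modulo }(w)^{N+1}.
\end{equation}
\emph{Step 3: Removal of the terms of low order in~$w$.}
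For $v\neq0$, the series $\widehat{H}(v,w)$ may still contain terms of order
less than~$N$ in~$w$. Choose $H_1,\ldots,H_\mu\in I$ such that the $t_z(H_i)$
form a basis of $t_z(I)$. Choose multi-indices $\delta_1,\ldots,\delta_\mu$ with
$|\delta_j|<N$ for which the matrix $(\partial_w^{\delta_j}H_i(z))_{i,j}$ is
invertible. By Cramer's rule, there are smooth functions $a_i(v)$ near $v=0$
such that
\[
H':=H-\sum_{i=1}^\mu a_i(v)\,H_i
\]
satisfies $\partial_w^{\delta_j}H'(v,0)=0$ for all~$j$ and all small~$v$.
We have $a_i(0)=0$, because $t_z(H)=0$ by~(\ref{lead}). After multiplication by
a cut-off function which equals~$1$ near~$z$, we may regard $H'$ as an element
of~$I$.

Let $z'\in Z$ be close to~$z$. By~(\ref{rank}), the polynomials $t_{z'}(H_i)$
form a basis of $t_{z'}(I)$. An element of this space is therefore determined by
its coefficients at $w^{\delta_1},\ldots,w^{\delta_\mu}$. Hence
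$t_{z'}(H')=0$. So for $|\delta|<N$, the function
$(\partial_w^\delta H')|_{y=0}$ vanishes on~$Z$ near~$z$. By~(\ref{dense}), all
its $v$-derivatives vanish at~$z$. Together with (\ref{lead}), this shows that
$\fa$ contains a series
\begin{equation}\label{good}
f_{\alpha,\beta}\in(w)^N\qquad\mbox{with}\qquad
f_{\alpha,\beta}\equiv w^\alpha q_\beta\quad\mbox{modulo }\,
(v)(w)^N+(w)^{N+1}.
\end{equation}
\emph{Step 4: Division.}
Call a monomial in~$w$ \emph{standard} if its $y$-exponent lies in~$\Delta$.
Let $t\geq N$. Each non-standard monomial of degree~$t$ can be written as
$w^{\alpha'}y^\beta$, where $\beta$ is a vertex and $|\alpha'|\geq N-|\beta|$.
Choose one such representation for each of them. The form $w^{\alpha'}q_\beta$
is the sum of $w^{\alpha'}y^\beta$ and terms whose $y$-exponent is larger.
By triangularity, these forms and the standard monomials of degree~$t$ are a
basis of the real forms of degree~$t$ in~$w$.

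Multiplying the series (\ref{good}) by monomials, we find elements of
$\fa\cap(w)^t$ which reduce to the forms $w^{\alpha'}q_\beta$ modulo
$(v)(w)^t+(w)^{t+1}$. By Nakayama's lemma, the $\R[[v]]$-module
$(w)^t/(w)^{t+1}$ is generated by elements of $\fa\cap(w)^t$ and the standard
monomials of degree~$t$. Apply this for $t=N,N+1,\ldots$, and use that
$\bigcap_t(\fa+(w)^t)=\fa$ by Krull's intersection theorem. It follows that each
element of $(w)^N$ is congruent modulo~$\fa$ to a series
\[
\sum_{\gamma\in\Delta}r_\gamma\,y^\gamma\qquad\mbox{with }\,r_\gamma\in\R[[u-z]].
\]
In particular, for $\beta\in\fN$ with $|\beta|\geq N$, there is an element of
$\fa$ of the form
\[
Q=y^\beta-\sum_{\gamma\in\Delta}r_\gamma\,y^\gamma.
\]
Taking Taylor series at~$z$ in Lemma~\ref{chev}, we see that every element
of~$\fa$ satisfies (\ref{E}) in the field of fractions of $\R[[u-z]]$.
For the series~$Q$, these equations read $r_\gamma=c_{\beta\gamma}$.
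Thus $c_{\beta\gamma}$ is regular at~$z$ whenever $|\beta|\geq N$.
It is also regular at~$z$ if $|\gamma|<b$, since $b\leq\ell$ and $z\in U_0$.
By Lemma~\ref{triang}, all $c_{\beta\gamma}$ are regular at~$z$, as required.
\end{proof}
{\bf Proof of Theorem~\ref{core}.}
We may assume that $\Omega$ meets~$X$. Consider the compact subanalytic sets
$Y\sub X\cap\overline{\Omega}$ for which $\Omega\setminus Y$ is stable.
The set $X\cap\overline{\Omega}$ is one of them. Choose $Y$ among them such that
$e:=\dim(Y\cap\Omega)$ is minimal, where $\dim\emptyset=-\infty$. All
derivatives of the functions in $I^m$ vanish in the interior of~$X$. So we may
remove the interior of~$Y$ from~$Y$, which shows that $e<d$.

Suppose that $e\geq0$. Then (\ref{hyp}) holds. For each of the finitely many
sets $\Gamma$ in Lemma~\ref{cells}, let $\Gamma_0\sub\Gamma$ be the graph over
the set $U_0$ from Proposition~\ref{key}. Then $\Gamma_0$ is definable and
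relatively open in~$Y$, and $\dim(\Gamma\setminus\Gamma_0)<e$.
By Lemma~\ref{nopoles}, $\Gamma_0$ is stable. Remove all the sets $\Gamma_0$
from~$Y$. We obtain a compact subanalytic set~$Y'$ such that $\Omega\setminus Y'$
is stable and $\dim(Y'\cap\Omega)<e$. This contradicts the choice of~$Y$.
Hence $Y\cap\Omega=\emptyset$, and $\Omega$ is stable. $\,\Box$

\section{Proof of Theorem~\ref{main} and its corollaries}\label{sec-final}
\begin{la}\label{semico}
A closed subanalytic set $X\sub\R^d$ which satisfies condition {\rm(i)} or
{\rm(ii)} of Proposition~{\rm\ref{cn}} is semicoherent.
\end{la}
\begin{proof}
By Proposition~\ref{cn} and Theorem~\ref{core}, every open ball is stable.
Let $f\in\bigcap_mC^m(X)$. Choose a smooth partition of unity $(\theta_i)$
on~$\R^d$ with compact supports. For each~$m$, the function $\theta_if$ has a
$C^m$-extension which is supported in $\supp\theta_i$. By Lemma~\ref{ML} with
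$Y=\emptyset$, it has a smooth extension. After multiplication by suitable
cut-off functions, these extensions have locally finite supports. Their sum is
then a smooth extension of~$f$. Now apply~\ref{bm}.
\end{proof}
{\bf Proof of Theorem~\ref{main}.}
The implication (d)$\Rightarrow$(a) is contained in Lemma~\ref{semico}, and
(a)$\Rightarrow$(b) was recalled in~\ref{bm}. For (c)$\Rightarrow$(b), take
$F=\R$.\\[2.3mm]
(b)$\Rightarrow$(d): The space $C^\infty(\R^d)$ is isomorphic to $s^{\N}$
(see \cite{Vo2}), so it has a sequence $(S_n)$ of smoothing operators.
If $\cE$ is an extension operator, the maps $\rho\circ S_n\circ\cE$ are
smoothing operators on $C^\infty(X)$.\\[2.3mm]
(b)$\Rightarrow$(c): Put $\Pi:=\cE\circ\rho$, and let $\widetilde{F}$ be a
completion of~$F$. By \cite[Proposition~1.2]{Glo}, the space
$C^\infty(\R^d,\widetilde{F})$ is the completed injective tensor product of
$\widetilde{F}$ and $C^\infty(\R^d)$. So $\id\otimes\,\Pi$ extends to a
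continuous linear self-map $\Pi_F$ of this space. It maps
$F\otimes C^\infty(\R^d)$ into the sequentially complete subspace
$C^\infty(\R^d,F)$. By \cite[Lemma~4.4]{Glo}, it therefore maps
$C^\infty(\R^d,F)$ into itself. By density,
\[
\psi\circ\Pi_F(G)=\Pi(\psi\circ G)\qquad
\mbox{for all $\psi\in F'$ and $G\in C^\infty(\R^d,F)$.}
\]
Consequently, $\Pi_F(G)$ depends only on $G|_X$ and agrees with~$G$ on~$X$.
The map which $\Pi_F$ induces on the quotient $C^\infty(X,F)$ is the desired
right inverse. $\,\Box$\\[2.3mm]
{\bf Proof of Corollary~\ref{dicho}.}
(a) Let $K$ be a cube which contains $X$ in its interior. By
Theorem~\ref{main}, $C^\infty(X)$ is isomorphic to a complemented subspace of
$C^\infty(K)\cong s$. As $X$ is infinite and compact, we have $e:=\dim X\geq1$.
So some relatively open subset of~$X$ is an $e$-dimensional submanifold
of~$\R^d$. Choose a closed cube in a chart of this submanifold. Restriction from
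$C^\infty(X)$ to this cube has a continuous linear right inverse, obtained from
\cite[Corollary~1.8]{Glo} and a cut-off function. Thus $C^\infty(X)$ contains a
complemented copy of $C^\infty([0,1]^e)\cong s$. A complemented subspace of~$s$
which contains a complemented copy of~$s$ is isomorphic to~$s$, by
Pe{\l}czy\'nski's decomposition method (see \cite{Vo2} or \cite[\S31]{MaV}).\\[2.3mm]
(b) As a quotient of $C^\infty(\R^d)$, the space $C^\infty(X)$ is nuclear.
The assertions follow from Lemma~\ref{semico}, since the partial sum operators
of a Schauder basis are smoothing operators and $s$ has a continuous norm.
$\,\Box$\\[2.3mm]
{\bf Proof of Corollary~\ref{exa}.}
The compact $3$-dimensional subanalytic subset of~$\R^5$ constructed
in~\cite{Paw} is not semicoherent (see also \cite{BM3}, \cite{FaG}).
Apply Theorem~\ref{main}. $\,\Box$\\[2.3mm]
{\bf Proof of Corollary~\ref{compo}.}
The kernel of $\phi^*$ is the ideal $I$ associated with $X:=\phi(M)$.
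It is complemented if and only if $\rho$ has a continuous linear right inverse.
Now combine Theorem~\ref{main} with~\ref{bm}. $\,\Box$\\[2.3mm]
{\bf Proof of Corollary~\ref{bundle}.}
A tubular neighbourhood and a cut-off function give a continuous linear right
inverse for the restriction map $C^\infty(\R^d)\to C^\infty(B)$. So
Theorem~\ref{main} proves the assertion for the trivial line bundle.
The bundle $E$ is a direct summand of a trivial bundle. Hence there are finitely
many smooth sections $\sigma_i$ of~$E$ and $\psi_i$ of the dual bundle with
$\sum_i\sigma_i\otimes\psi_i=\id_E$. If $\cE$ is a right inverse for scalar
functions, then $\sigma\mapsto\sum_i\cE(\psi_i(\sigma))\,\sigma_i$ is one for
sections. Conversely, $\sum_i\psi_i(\sigma_i)$ is the rank~$n$ of~$E$.
So if $\cE$ is a right inverse for sections, then
$f\mapsto\frac{1}{n}\sum_i\psi_i(\cE(f\sigma_i|_X))$ is one for scalar
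functions. $\,\Box$

\end{document}
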